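\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\pf}{\noindent\textit{Proof}: }
\newcommand{\fin}{\hfill$\diamondsuit$\medskip}

\title{Inverse scattering in stationary axisymmetric black hole spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

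\begin{document}
\maketitle

\begin{abstract}
We prove that finitely many modes of a scalar field determine the whole exterior region of a stationary axisymmetric black hole, ergoregion included. The metric is only assumed to be smooth: we use no field equation, analyticity, smallness or separation of variables. The data are either the response to sources in an arbitrarily thin ring around the axis or, if the far region is a known Kerr-Newman(-de Sitter) one, the reflection matrices. Two energies and two azimuthal numbers determine the metric up to isometry. Six modes of a charged field also determine the electromagnetic field. For the wave equation we characterize the sets of modes that suffice. Three modes never do, and neither do all the modes of a single energy.
\end{abstract}

\section{Introduction}

Can observers who remain outside a black hole find its geometry by sending waves at it? Daud\'e and Nicoleau showed in \cite{DN2} that they can, provided they know in advance that the black hole is of (de Sitter)-Reissner-Nordstr\"om type. The unknowns are then three numbers. In the present paper the unknown is the metric itself. It is stationary and axisymmetric, as expected of a rotating black hole in equilibrium, and is otherwise an arbitrary smooth metric. It need not solve any field equation or be close to a known solution, and it may have an ergoregion.

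We probe the spacetime with a Klein-Gordon field of known mass $\mu$ and charge $q$. A \emph{mode} is a pair $(\omega,m)$, corresponding to the dependence $e^{-i\omega t+im\varphi}$. We consider two experiments. In the first, the observers occupy a thin ring around the axis, place sources there and record the field in the same ring. In the second, they send waves from infinity or from the cosmological horizon and record the reflection matrix $R(\omega,m)$. In neither do they have access to the event horizon. We prove the following.
\begin{itemize}
\item The first experiment, performed at four suitable modes, determines the metric of the entire exterior up to isometry. If $q\ne0$, six modes determine both the metric and the electromagnetic field (Theorem \ref{main}). The geometry need not be known anywhere beforehand.
\item The same holds for the second experiment, among black holes with a given Kerr-Newman or Kerr-Newman-de Sitter far region (Theorem \ref{refl}).
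\item For $q=\mu=0$, our condition on the set of modes is also necessary (Proposition \ref{sharp}).
\end{itemize}
For instance, a stationary axisymmetric black hole that responds to scalar waves like a Kerr black hole, for $m=0,1$ and for two positive energies, has the Kerr metric all the way down to its horizon.

We recall what was known. The parameters of spherical black holes were recovered from Dirac fields at high energy or on an interval of energies in \cite{DN1,DN2}, and at a fixed energy in \cite{DN3,Go1}. The closest result to ours is the memoir \cite{DN4}, where one energy and two azimuthal numbers determine a Kerr-Newman-de Sitter black hole within that family. These works, and their extensions to Liouville and St\"ackel manifolds \cite{DKN,Go2}, rest on separation of variables. Without separation, S\'a Barreto \cite{SB} recovered asymptotically hyperbolic metrics from all energies; this is the optical geometry of a static black hole. For rotating metrics, Eskin \cite{Es1,Es2} used boundary measurements for all times to recover the metric outside the ergoregion, and in two space dimensions he also located the horizon. His determination of the metric stops at the ergosurface, where the equation at fixed energy ceases to be elliptic. We know of no earlier uniqueness theorem for a general smooth black hole metric inside the ergoregion. In exchange for this generality we use scalar fields instead of Dirac fields and, unlike \cite{DN2,DN4}, we assume in the second experiment that the far region is known.

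Section \ref{s2} describes the spacetimes, reduces each mode to a magnetic Schr\"odinger equation on the two-dimensional orbit space, and constructs the reflection matrices. Section \ref{s3} solves the first inverse problem. Section \ref{s4} solves the second and proves that the number of modes is optimal.

We end with the main tool. The reduced equation is elliptic also in the ergoregion, but the two-dimensional uniqueness theorems of \cite{Bu,IUY,GT,CLT} do not apply to it. The surface is unknown and only a small part of it is observed. The potential is singular at the axis and at the horizons, and the radiation condition is not selfadjoint. We therefore use a continuation theorem for Green functions (Theorem \ref{local}) that is purely local and ignores all boundary conditions.

The scheme of its proof is due to the recent preprints of OpenAI \cite{OA1,OA2} on the anisotropic Calder\'on problem: continue a mixed Green kernel outside a tube around the diagonal, and shrink the tube by a bootstrap on moments. Their theorems concern the Dirichlet problem at zero frequency in dimension at least three, and we do not use them. We replace their main estimate, which relies on spherical harmonics, by a maximum principle on complex discs. Lemma \ref{cross} is the classical method of doubly orthogonal bases \cite{Ze,JP}. Identifying points through Green functions goes back to \cite{LU,LLS}; see also \cite{CLLT} for equations with a potential.

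\section{Stationary axisymmetric black holes and Klein-Gordon equation}\label{s2}

All coefficients are smooth, and the signature is $(-,+,+,+)$.

\subsection{Stationary axisymmetric black holes}

We remove the axis and write $(\varphi^0,\varphi^1)=(t,\varphi)$. An \emph{exterior} is a manifold $\R_t\times S^1_\varphi\times X$, with $X$ a simply connected surface without boundary, equipped with a metric and an electromagnetic potential
\begin{equation}\label{metric}
g=h+\Gamma_{ab}(d\varphi^a+\vartheta^a)(d\varphi^b+\vartheta^b),\qquad
\A=\A_a(d\varphi^a+\vartheta^a)+\A_X .
\end{equation}
Here $h$ is a Riemannian metric on $X$, the $\vartheta^a$ and $\A_X$ are real one-forms on $X$, the $\A_a$ are real functions on $X$, and $\Gamma$ is a symmetric matrix function on $X$ of signature $(-,+)$. This is the general form of invariant fields for which the orbits of the symmetry group are timelike surfaces. The field $\p_t$ itself may be spacelike. We put $\rho=|\det\Gamma|^{1/2}$ and require:
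\begin{itemize}
\item[(C)] a curve in $X$ of finite $h$-length, on which $\rho$ has a positive lower bound, is relatively compact.
\end{itemize}
Since $\rho$ vanishes on the axis and on Killing horizons, (C) says that nothing else has been removed. Degenerate horizons, several horizons and any sign of the cosmological constant $\Lambda$ are allowed.

To define reflection matrices we need more structure at the ends. Let $\Sigma=\R\times S^2$, with rotation field $\Phi=\p_\varphi$. A \emph{regular black hole} is $\R_t\times\Sigma$ with
\begin{equation}\label{reg}
g=-N^2(dt+\vartheta)^2+\gamma_{ij}e^ie^j,\quad e^i=dx^i-\Omega\Phi^i(dt+\vartheta),\quad \A=\A_0(dt+\vartheta)+\A_\Sigma .
\end{equation}
The functions $N>0,\Omega,\A_0$, the one-forms $\vartheta,\A_\Sigma$ and the Riemannian metric $\gamma$ are rotation invariant on $\Sigma$, and $\vartheta(\Phi)=0$. With $n=\p_t+\Omega\Phi$, we assume:
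\begin{itemize}
\item[(H)] One end of $\Sigma$ is compactified by a sphere, the event horizon. The rotations and all the coefficients extend smoothly to it, with $\gamma$ positive definite. The function $N$ is a defining function of this sphere, and $\kappa=|dN|_\gamma$, $\Omega$ and $\A(n)$ are constant on it.
\item[(F)] The other end, the \emph{far region}, is a region $\{r>r_*\}$ of a Kerr-Newman(-de Sitter) solution in Boyer-Lindquist coordinates. It extends to infinity if $\Lambda=0$, and to a nondegenerate cosmological horizon if $\Lambda>0$.
\end{itemize}
Subextremal Kerr-Newman(-de Sitter) black holes are examples. A regular black hole with its axis removed is an exterior, with $X=\R\times(0,\pi)$ and $\rho=N|\Phi|_\gamma$.

\subsection{Klein-Gordon equation and direct scattering results}

Let $P=-\mathrm{tr}_g(\nabla-iq\A)^2+\mu^2$, with $q\in\R$ and $\mu\geq0$. We write a mode as $k=(k_0,k_1)=(-\omega,m)\in\R\times\Z$. For a function $f$ on $X$, (\ref{metric}) gives $P(e^{ik_a\varphi^a}f)=e^{ik_a\varphi^a}P_kf$, where $P_k=\rho^{-1/2}L_k\,\rho^{1/2}$ and
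\begin{equation}\label{Lk}
\begin{gathered}
L_k=-\mathrm{tr}_h(\nabla-i\theta_k)^2+V_k,\qquad \theta_k=k_a\vartheta^a+q\A_X,\\
V_k=\Gamma^{ab}(k_a-q\A_a)(k_b-q\A_b)+\mu^2+\rho^{-1/2}\Delta_h\rho^{1/2}.
\end{gathered}
\end{equation}
The ergoregion only affects the sign of the coefficient of $m^2$ in $V_k$.

A \emph{Green operator} is a continuous linear map $\mathsf G_k:C_0^\infty(X)\to C^\infty(X)$ such that $P_k\mathsf G_kf=\mathsf G_kP_kf=f$ for $f\in C_0^\infty(X)$. Its \emph{response} on an open set $U\subset X$ is the map $f\mapsto(\mathsf G_kf)|_U$ on $C_0^\infty(U)$. We now construct the physical Green operator of a regular black hole by limiting absorption.

Put $\varpi=\omega-m\Omega+q\A(n)$. Consider the elliptic operator on $\Sigma$ associated with the form
$$
\int_\Sigma\Big(|(\nabla-iq\A_\Sigma+i\omega\vartheta)u|_\gamma^2+(\mu^2-N^{-2}\varpi^2)|u|^2\Big)N\,d\mathrm{vol}_\gamma .
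$$
It commutes with rotations, and on functions with $\Phi u=imu$ it is the action of $P$ on $e^{-i\omega t}u$. We work with such functions only. Let $\sigma_H$ be the value of $\varpi$ on the event horizon. Let $\sigma_\infty$ be its value on the cosmological horizon if $\Lambda>0$, and $\sigma_\infty=\mathrm{sgn}(\omega)\sqrt{\omega^2-\mu^2}$ if $\Lambda=0$. We assume that $\sigma_H$ and $\sigma_\infty$ are real and nonzero.

Each end has a coordinate $\xi\to+\infty$ in which, after multiplying the unknown and the equation by nonvanishing functions, the operator becomes
\begin{equation}\label{end}
\PP=-(\p_\xi+z)D+B+\mathcal Q,\qquad D=\p_\xi-z .
\end{equation}
Here $\PP+\p_\xi^2$ is a $\xi$-dependent symmetric operator on $L^2(S^2)$, and $z(\xi)$ tends to $i\sigma_H$ or $i\sigma_\infty$. For large $\xi$, with norms in $L^2(S^2)$,
\begin{equation}\label{endest}
\re z=O(\xi^{-2}),\quad B\geq0,\quad \p_\xi(\xi B)\leq-\tfrac12B,\quad \|\mathcal Qu\|\leq C\xi^{-3}\big(\|u\|+\|B^{1/2}u\|\big).
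\end{equation}
At the event horizon, use the normal form $N^{-2}\gamma=d\xi^2+e^{2\kappa\xi}\gamma_\xi$, where $\gamma_\xi$ is smooth in $e^{-\kappa\xi}$ \cite{GL}. Gauge away the $d\xi$ component of the magnetic potential and conjugate by the square root of the density. Then $z=i\sigma_H$, the operator $B$ is $e^{-2\kappa\xi}$ times a divergence form operator with principal part $-\Delta_{\gamma_\xi}$, and the other terms decay exponentially.

In the far region the equation separates \cite{Ca}. In the tortoise coordinate, $\PP=-\p_\xi^2+V(\xi)+b(\xi)B_0$, where $B_0\geq0$ has an orthonormal eigenbasis $(Y_l)$, and we take $B=bB_0$. If $\Lambda>0$, then $V+\sigma_\infty^2$ decays exponentially, $b'/b$ has a negative limit, and $z=i\sigma_\infty$. If $\Lambda=0$, then $\p_\xi^j(V+\sigma_\infty^2)=O(\xi^{-1-j})$ and $\xi b'/b\to-2$, and we take $z=i\,\mathrm{sgn}(\omega)\sqrt{-V}-V'/4V$. In both cases the $l$-th radial equation has Jost solutions $f_l^+\sim e^{\int z}$ and $f_l^-=\overline{f_l^+}$, with $Df_l^+\in L^2$ and $Df_l^-\notin L^2$.

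We call $u$ \emph{outgoing} if $Du$ and $B^{1/2}u$ are square integrable in both ends. The mode is \emph{non-resonant} if $\sigma_H,\sigma_\infty$ are real and nonzero and the homogeneous equation has no outgoing solution other than $0$.

\begin{lemma}\label{lap}
(i) If $\sigma_H,\sigma_\infty$ are real and $\sigma_H\sigma_\infty>0$, the mode is non-resonant. For each $m$, this is the case for all large $|\omega|$.

(ii) At a non-resonant mode, each compactly supported source produces a unique outgoing solution, which depends continuously on the source. This defines a Green operator.
\end{lemma}

\pf Since $\re z$ is integrable, Hardy's inequality gives $\int\xi^{-2}\|v\|^2\leq C\int\|Dv\|^2$ on any interval $(\xi_0,\xi_1)$ with $v(\xi_0)=0$.

(i) Let $u$ be an outgoing solution. In each end the flux $\im\langle\p_\xi u,u\rangle=\im z\,\|u\|^2+\im\langle Du,u\rangle$ is constant. The last term tends to $0$ along a sequence, because $\xi^{-1}\|u\|\|Du\|$ is integrable. So the two fluxes cannot have opposite signs, and by Green's formula both vanish. In the far region $u=\sum a_lf_l^+Y_l$, with flux a nonzero multiple of $\sum|a_l|^2$. Hence $u$ vanishes there, and everywhere by unique continuation.

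(ii) Truncate both ends at $\xi=\xi_1$ and impose $Du=0$ there. This Robin problem is Fredholm of index zero. If $v$ satisfies the boundary condition and vanishes for $\xi\leq\xi_0$, integration by parts gives
$$
\re\!\int\!\langle(\PP-\mathcal Q)v,\xi Dv\rangle\geq\int\Big((\tfrac12-\xi\re z)\|Dv\|^2-\big\langle\big(\tfrac12\p_\xi(\xi B)+\xi\re z\,B\big)v,v\big\rangle\Big).
$$
For $\xi_0$ large, (\ref{endest}) and Hardy's inequality then yield, uniformly in $\xi_1$,
$$
\int\big(\|Dv\|^2+\|B^{1/2}v\|^2+\xi^{-2}\|v\|^2\big)\leq C\int\xi^2\|\PP v\|^2 .
$$
Let $u$ solve the truncated problem with a source $f$ supported in a fixed compact set. With a cutoff and interior elliptic estimates, we bound the left side for $u$, and the local $H^2$ norms of $u$, in terms of $\|f\|_{L^2}+\|u\|_{L^2(\Sigma_0)}$, where $\Sigma_0$ is a fixed compact set. The last term can be dropped for large $\xi_1$. Otherwise a normalized sequence would converge locally to a nonzero outgoing solution of the homogeneous equation. So the truncated problems are solvable with uniform bounds, and we let $\xi_1\to\infty$. Compactly supported functions are outgoing, so uniqueness gives $\mathsf G_kP_kf=f$. \fin

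Let $k$ be non-resonant, and let $\chi$ be a cutoff supported in the far region and equal to $1$ for large $\xi$. For each $l$ there is a unique solution $u_l$ of the homogeneous equation such that $u_l-\chi f_l^-Y_l$ is outgoing. In the far region
\begin{equation}\label{R}
u_l=f_l^-Y_l+\sum_{l'}R_{l'l}(k)\,f_{l'}^+Y_{l'} .
\end{equation}
We call $R(k)$ the \emph{reflection matrix}. It is not diagonal in general.

\section{The inverse problem for local measurements}\label{s3}

A set $\K$ of modes is \emph{determining} if no nonzero real polynomial of the following type vanishes on it: $s_0+S^{ab}k_ak_b$ when $q=0$, and any polynomial of degree at most two when $q\neq0$. Every determining set contains one with four elements if $q=0$, and with six if $q\ne0$. For $q=0$ an example is $\omega\in\{\omega_1,\omega_2\}$, $m\in\{0,1\}$, with $\omega_1^2\neq\omega_2^2$. For $q\neq0$ an example is given by the pairs $(\omega_j,m)$ with $j,m\geq0$ and $j+m\leq2$, for three distinct energies $\omega_0,\omega_1,\omega_2$.

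We compare two exteriors, labelled $1$ and $2$, under two assumptions.\medskip

\noindent\emph{Assumption 1}: The constants $\mu$ and $q$ are the same for both, and $\K$ is determining.\medskip

\noindent\emph{Assumption 2}: A nonempty connected open subset $U$ of $X_1$ is identified with an open subset of $X_2$. For each $k\in\K$, the two exteriors have Green operators with the same response on $U$.

\begin{theorem}\label{main}
Under Assumptions 1 and 2, there is a diffeomorphism
$$
\Psi(\varphi^a,x)=(\varphi^a+\chi^a(x),F(x))
$$
from the first exterior onto the second, equal to the identity over $U$, such that $\Psi^*g_2=g_1$. If $q\ne0$, then $\Psi^*\A_2-\A_1$ is the differential of a function on $X_1$.
\end{theorem}

The proof rests on a local statement in the plane. Consider operators
\begin{equation}\label{L}
L=\p\db+A\p+B\db+C
\end{equation}
with smooth complex coefficients. A \emph{Green function} of $L$ is the kernel $G(x,y)$ of a two-sided inverse on $C_0^\infty$, in the sense above. A pair $(F,c)$ \emph{intertwines} $L_1$ and $L_2$ on an open set if $F$ is holomorphic, $F'\ne0$, $c$ is smooth and nowhere zero, and
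$$
L_1(c\cdot u\circ F)=|F'|^2c\cdot(L_2u)\circ F\qquad\text{for all smooth }u.
$$

\begin{theorem}[Continuation across a line]\label{local}
Let $L_1,L_2$ be operators (\ref{L}) on discs centred at $0$, with Green functions $G_1,G_2$. Let $H$ be a half-disc $\{\re x>0,\ |x|<\mathrm{const}\}$. Suppose that $(F,c)$ intertwines $L_1$ and $L_2$ on $H$, that $F$ is injective, that $F(x)\to0$ as $x\to0$, and that
\begin{equation}\label{GG}
G_1(x,y)=c(x)\,G_2(F(x),F(y))\,c(y)^{-1},\qquad x,y\in H,\ x\ne y .
\end{equation}
Then $(F,c)$ extends to an intertwining pair near $0$.
\end{theorem}

The strategy is as follows. By (\ref{GG}), $G_1$ and $G_2$ glue to a kernel that solves the first equation in $x$ and the second in $y$. We extend $F$ smoothly, and continue this kernel to the outside of a thin tube around the graph of $F$. If $\db F$ is small compared with the radius of the tube, the kernel continues a little further and obeys a uniform bound. That bound in turn shows that $\db F$ is small. So the tube collapses onto the graph.

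\subsection{The mixed Green kernel}

We use unique continuation for smooth second order elliptic equations on connected surfaces without further mention.

\begin{lemma}\label{jets}
Let $G$ be a Green function of an operator of the local form (\ref{L}) on a connected surface, and let $O$ be a nonempty open subset.

(i) If $x\neq x'$, then $G(x,\cdot)$ and $G(x',\cdot)$ are linearly independent on $O\setminus\{x,x'\}$.

(ii) At any point $x$, the values of $u,\p u,\db u,\db^2u$ can be prescribed arbitrarily, with $u$ a finite linear combination of the $G(\cdot,y)$, $y\in O\setminus\{x\}$.
\end{lemma}

\pf If one of the claims fails, some nonzero combination $T$ of the corresponding point functionals annihilates these $G(\cdot,y)$. The distribution $v=G^tT$ solves $L^tv=T$ and vanishes on an open set. It is therefore supported in $\supp T$. At each point of this support, the part of $T=L^tv$ of highest order is then divisible by $\p\db$. This is false for our $T$. \fin

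We pass to first order systems. Write $L=(\p+B)(\db+A)+C'$, and solve $\db\alpha=A$, $\p\beta=B$ near $0$. To functions $u$ and $v$ associate
\begin{equation}\label{ops}
(u_+,u_-)=\big(e^\alpha u,\ e^\beta(\db+A)u\big),\qquad (v_+,v_-)=\big(e^{-\alpha}(\p-B)v,\ e^{-\beta}v\big).
\end{equation}
With $p=e^{\alpha-\beta}$ and $\tilde p=-C'e^{\beta-\alpha}$, the equations $Lu=0$ and $L^tv=0$ become respectively
\begin{align}
\db u_+&=pu_-,&\p u_-&=\tilde pu_+,\label{Du}\\
\db v_+&=\tilde pv_-,&\p v_-&=pv_+.\label{Dv}
\end{align}
For solutions, the form $u_+v_+dy+u_-v_-d\bar y$ is closed. Both systems keep their form under holomorphic changes of variable, if the $u_\pm$ are transformed as functions and $v_+dy+v_-d\bar y$ as a one-form.

Apply the first operation in (\ref{ops}) in $x$, and the second in $y$, to $\pi G$. We obtain a matrix $\G=(\G_{\pm\pm})$. Off the diagonal, and up to constant factors in its columns, $\G$ is the kernel of a two-sided inverse of the elliptic system (\ref{Du}). Such a kernel differs from that of a parametrix by a smooth function. Hence
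\begin{equation}\label{sing}
\G(x,y)=\mathrm{diag}\Big(\frac1{y-x},\frac1{\bar x-\bar y}\Big)+O\big(|\log|x-y||\big).
\end{equation}
In particular, solutions of (\ref{Du}) satisfy Cauchy's formula on small circles around $x$:
\begin{equation}\label{cauchy}
\binom{u_+}{u_-}(x)=\frac1{2\pi i}\oint\G(x,y)\binom{u_+dy}{u_-d\bar y}.
\end{equation}

Assume now the hypotheses of Theorem \ref{local}. A \emph{matched pair} $u=(u^1,u^2)$ consists of solutions of $L_ju^j=0$ near $0$ such that $u^1=c\cdot u^2\circ F$ on $H$ near $0$. By (\ref{GG}), $\big(c(y)G_1(\cdot,y),G_2(\cdot,F(y))\big)$ is a matched pair if $y\in H$ and $F(y)\ne0$. By Lemma \ref{jets}, there is a matched pair with $u^1(0)u^2(0)\ne0$, so $c$ has a finite nonzero limit at $0$. By the same lemma, we can fix a four-dimensional space $\mathcal Z$ of matched pairs on which
$$
u\mapsto(u^2_+,\ u^2_-,\ \p u^2_+,\ \db u^2_-)(\eta)\in\C^4
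$$
is bijective for all $\eta$ near $0$. Let $Z_\eta\in\mathcal Z$ be the preimage of $(0,0,1,0)$, and put $\Pi(x,\eta)=Z^1_{\eta,+}(x)$.

For $x\in H$ we have $\Pi(x,\eta)=c_+(x)Z^2_{\eta,+}(F(x))$, where $c_+=ce^{\alpha_1-\alpha_2\circ F}$. Differentiating $Z^2_{\eta,+}(\eta)=0$ shows that $\Pi=0$, $\p_\eta\Pi=-c_+$ and $\db_\eta\Pi=0$ at $\eta=F(x)$. Let $x\to0$. The implicit function theorem gives a smooth extension of $F$ near $0$, defined by
\begin{equation}\label{defF}
\Pi(x,F(x))=0 .
\end{equation}
Choose matched pairs $u,\tilde u$ with $u^1(0)\neq0$ and $d(\tilde u^1/u^1)(0)\ne0$. Since $\tilde u^1/u^1=(\tilde u^2/u^2)\circ F$ on $H$, the complex linear map $dF(0)$ is nonzero. After a linear change of the second coordinate, $F(x)=x+O(|x|^2)$.

The \emph{mixed kernel} is the function equal to $c(x)G_2(F(x),y)$ if $x\in H$, and to $G_1(x,F^{-1}y)c(F^{-1}y)$ if $y\in F(H)$. These definitions agree by (\ref{GG}). Multiply it by $\pi$ and apply (\ref{ops}), for $L_1$ in $x$ and for $L_2$ in $y$. The resulting matrix $K$ is a \emph{bisolution}: its columns solve (\ref{Du}) for $L_1$ in $x$, and its rows solve (\ref{Dv}) for $L_2$ in $y$. Intertwining implies $A_1+\db c/c=\overline{F'}A_2\circ F$ and $B_1+\p c/c=F'B_2\circ F$. Therefore
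\begin{equation}\label{Kform}
K=J(x)\,\G_2(F(x),y)\quad(x\in H),\qquad K=\G_1(x,F^{-1}y)\,J'(y)\quad(y\in F(H)),
\end{equation}
where $J,J'$ are diagonal and bounded near $0$. The matrix $J$ is the one relating $(u^1_+,u^1_-)$ to $(u^2_+,u^2_-)\circ F$ for matched pairs.

We now zoom in. For small $\delta>0$, substitute $\delta\frac{x-1}{x+1}$ for $x$ and $\delta\frac{y-1}{y+1}$ for $y$, keeping the names of all objects. The point $0$ becomes $1$, and $H$ becomes $\{|x|>1\}$ on compact subsets of $\C\setminus\{-1\}$. On such sets, as $\delta\to0$, the coefficients $p_j,\tilde p_j$ tend to $0$ and $F$ tends to the identity, in $C^\infty$. Put
$$
w=y-F(x),\qquad \N=e^{|x|^2}\max\big\{|wK_{++}|,\ |wK_{--}|,\ |w|^{1/4}|K_{+-}|,\ |w|^{1/4}|K_{-+}|\big\}.
$$
By (\ref{sing}) and (\ref{Kform}), the following hold uniformly for small $\delta$.
\begin{itemize}
\item[(K1)] $K$ is defined and bounded on each compact subset of $\{x,y\neq-1,\ x\ne y,\ \max(|x|,|y|)>1\}$.
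\item[(K2)] $\N$ is bounded when $|x|>1$, $w\neq0$, and $x,y$ stay in a compact subset of $\C\setminus\{-1\}$.
\end{itemize}

\subsection{Continuation away from the diagonal}

\begin{lemma}\label{cross}
For $j=1,2$, let $D_j\subset\C$ be a bounded domain, $E_j\Subset D_j$ nonempty and open, $\psi_j$ harmonic in $D_j$, and $\chi_j\in C_0^\infty(D_j)$. Assume that each point of $\supp d\chi_j$ either satisfies $\psi_j\leq0$, or lies in $E_j$ and satisfies $\psi_j\leq1$. Put
$$
O_j=\{\psi_j>0\}\cap\mathrm{int}\{\chi_j=1\},\qquad \OO=\{(x,y)\in O_1\times O_2:\ \psi_1(x)+\psi_2(y)>1\}.
$$
Let $K$ be a bounded bisolution on the cross $(D_1\times E_2)\cup(E_1\times D_2)$. Then there is a bisolution on $\OO$ that equals $K$ on the intersection of $\OO$ with the cross. On a compact subset of $\OO$ it is bounded by $C\sup|K|$, with $C$ uniform for coefficients bounded in $C^\infty$. Moreover, each component of a slice $\{y:(x,y)\in\OO\}$ meets $E_2$.
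\end{lemma}

\pf For real $\phi$ and compactly supported $f$, integration by parts gives $\|e^\phi\db f\|^2\geq\frac12\int\Delta\phi\,|e^\phi f|^2$, and the same holds with $\p$. Let $u$ solve the $j$-th system in $D_j$. Take $f=\chi_ju_\pm$ and $\phi=\tau\psi_j+C_0|x|^2$, with $C_0$ large enough to absorb the coefficients. For $\tau\geq0$ we get
$$
\|e^{\tau\psi_j}\chi_ju\|_{L^2}\leq C\big(e^\tau\|u\|_{L^2(E_j)}+\|u\|_{L^2(D_j)}\big).
$$
Let $0<\theta<1$. Optimizing in $\tau$ and using interior regularity gives
\begin{equation}\label{two}
|u|\leq C\|u\|_{L^2(E_j)}^\theta\|u\|_{L^2(D_j)}^{1-\theta}\quad\text{on compact subsets of }O_j\cap\{\psi_j>\theta\}.
\end{equation}

Consider the Hilbert space of $L^2$ solutions of the second system in $D_2$. Restriction to $L^2(E_2)$ is injective and factors through every Sobolev space on a neighbourhood of $\overline{E_2}$. So its singular values $s_n>0$ decay faster than any power of $n$. Let $(b_n)$ be a corresponding orthonormal basis. It is also orthogonal in $L^2(E_2)$, with norms $s_n$. The column vectors
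$$
a_n(x)=s_n^{-2}\langle K(x,\cdot),b_n\rangle_{L^2(E_2)}
$$
solve the first system in $D_1$. Normalize $\sup|K|=1$. Then $|a_n|\leq Cs_n^{-1}$ on $D_1$. On $E_1$ we have $a_n(x)=\langle K(x,\cdot),b_n\rangle_{L^2(D_2)}$, so $|a_n|\leq C$. By (\ref{two}), near any point of $\OO$,
$$
|a_n(x)||b_n(y)|\leq Cs_n^{\theta_1+\theta_2-1}\quad\text{with }\theta_1+\theta_2>1 .
$$
Thus $\sum a_n(x)b_n(y)$ converges locally uniformly on $\OO$ to a bisolution, with the stated bound.

For $x\in E_1$, the series converges to $K(x,\cdot)$ in $L^2(D_2)$. If $f\in L^2(E_2)$ is orthogonal to all the $b_n$, then $\langle K(x,\cdot),f\rangle$ vanishes on $E_1$, hence on $D_1$. So for $x\in D_1$ the series converges to $K(x,\cdot)$ in $L^2(E_2)$. This proves the agreement with $K$.

Finally, a slice is a set $O_2\cap\{\psi_2>d\}$ with $d\geq0$. If a component missed $E_2$, then $\psi_2\leq d$ would hold on its boundary, contrary to the maximum principle. \fin

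Let $Q=\{|x|<2,\ \re x>-\frac12\}$ and $Q'=\{|x|<\frac32,\ \re x>0\}$.

\begin{lemma}\label{start}
For each small $\e>0$ there is $M$ with the following property. For all small $\delta$, the kernel $K$ extends from $\{|x|>1\}$ to a bisolution on
$$
\U_0=\{(x,y):\ x\in Q',\ 0<|w|<\tfrac14,\ \text{and either }|w|>\e/2\text{ or }|x|>1\},
$$
and $\N\leq M$ on $\U_0$.
\end{lemma}

\pf Let $\eta=\e/100$, fix $e\in\C$ with $|e|=1$, and write $\bar ex=x'+ix''$. Put
\begin{gather*}
D_1=\{-2<x'<3,\ |x''|<R+2,\ |x+1|>1/R\},\\
E_1=\{2+\eta<x'<2+4\eta,\ |x''|<R+1\},\\
\psi_1=\tfrac14(x'+2)-2\eta+\tau\big(x'^2-x''^2+\log|x+1|\big).
\end{gather*}
Take $\chi_1\in C_0^\infty(D_1)$ supported in $\{x'<2+3\eta\}$ and equal to $1$ on the set
$$
\{-2+\eta\leq x'\leq2+2\eta,\ |x''|\leq R,\ |x+1|\geq2/R\}.
$$
Choose first $\tau>0$ small compared with $\eta$, and then $R$ large. Then $\psi_1\leq1$ on $\supp\chi_1$. Also $\psi_1\leq0$ where $x'\leq-2+\eta$, where $|x''|\geq R$, and where $|x+1|\leq2/R$. Define $D_2,E_2,\psi_2,\chi_2$ in the same way with $-e$ in place of $e$. By (K1), Lemma \ref{cross} applies uniformly in $\delta$. On $Q\times Q$,
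$$
\psi_1(x)+\psi_2(y)=1+\tfrac14\re\bar e(x-y)-4\eta+O(\tau).
$$
So $\OO$ contains the closure of the convex set
$$
W_e=\{(x,y)\in Q\times Q:\ |x-y|<\tfrac12,\ \re\bar e(x-y)>\e/4\}.
$$

Let $x\in Q$ with $|x|>1$. For small $\delta$, the slice of $\OO$ over $x$ does not contain $F(x)$, and each of its components meets $E_2$. By unique continuation in $y$, the extension equals the original $K$ on this slice. If $W_e\cap W_{e'}$ is nonempty, it is connected and contains a point with $x=\frac54$, so the two extensions agree on it. Finitely many $W_e$ cover $\{(x,y)\in Q\times Q:\ \e/3<|x-y|<\frac12\}$. Together with (K2), this proves the lemma. \fin

\subsection{Shrinking the tube}

For $\lambda\geq0$ and $0\leq s\leq\frac32$, put
$$
\Theta_\lambda(s)=\int_0^\lambda e^{\tau(s-1/2)}d\tau,\qquad r_\lambda(x)=e^{-\Theta_\lambda(\re x)} .
$$
The radius $r_\lambda$ is strictly decreasing in $\lambda$, and
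\begin{equation}\label{Theta}
\Theta_\lambda\leq4\ \ (s\leq\tfrac14),\quad \Theta_\lambda\geq\lambda\ \ (s\geq\tfrac12),\quad \Theta_\lambda''\geq\Theta_\lambda-2,\quad 0\leq\Theta_\lambda^{(j)}\leq C_j\Theta_\lambda^{j+1}.
\end{equation}
For $s\geq\frac12$ the last bound follows from $\Theta_\lambda^{(j)}\leq\lambda^j\Theta_\lambda$. For $s<\frac12$, let $l=\min(\lambda,(\frac12-s)^{-1})$; then $\Theta_\lambda\geq l/3$ and $\Theta_\lambda^{(j)}\leq j!\,l^{j+1}$. Define
\begin{align*}
\U_\lambda&=\U_0\cup\{x\in Q',\ r_\lambda(x)<|w|<\tfrac14\},\\
S_\lambda&=\{x\in Q',\ |x|\leq1,\ r_\lambda(x)\leq|w|\leq\e\}.
\end{align*}
For $\e<e^{-4}$, the set $S_\lambda$ is compact and lies in $\{\re x>\frac14\}$. Extensions of $K$ to $\U_\lambda$ are unique, since the slices with $x$ fixed are annuli. The bootstrap assumption is
\begin{equation}\label{boot}
|\db F|\leq r_\lambda^{7/4}\quad\text{on }Q'.
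\end{equation}

From now on, $\delta$ is so small that Lemma \ref{start} applies, that $|p_j|,|\tilde p_j|\leq1$ on $Q$, and that $\|F-\mathrm{id}\|_{C^{30}(Q)}\leq\e$. Constants $C$ do not depend on $\e,\delta,\lambda$. The symbol $o(\cdot)$ refers to $\e\to0$, uniformly in everything else. The next three statements hold once $\e$ is small enough.

Fix $(x_0,y_0)\in S_\lambda$, and let $w_0=w(x_0,y_0)$ and $a=|w_0|\leq\e$. Define an auxiliary function by
$$
\Theta_*=\Theta_\lambda\ \text{ if }a\leq2r_\lambda(x_0),\qquad \Theta_*(s)=(s-\re x_0)^2\ \text{ otherwise}.
$$
Put $\nu=\log|w|+\Theta_*(\re x)$ and $\nu_0=\nu(x_0,y_0)$. With derivatives taken at $\re x_0$, put $\ell(\zeta)=\Theta_*'\zeta+\frac14\Theta_*''\zeta^2$.

\begin{lemma}\label{discs}
Assume (\ref{boot}). There are two discs in $\U_0\cup S_\lambda$, passing through $(x_0,y_0)$ at $\zeta=0$, with the following properties.

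(i) The first is $\zeta\mapsto(x_0+\zeta,y(\zeta))$, $|\zeta|\leq a^{1/2}$. The function $y$ is holomorphic, $y'=\p F(x_0)+o(1)$ and $|y''|\leq C$. On this disc,
$$
\log|w|=\log a-\re\ell(\zeta)+o(|\zeta|^2),\qquad \nu\geq\nu_0+|\zeta|^2/8 .
$$

(ii) The second is $\zeta\mapsto(x(\zeta),y(\zeta))$, $|\zeta|\leq\zeta_0$, where $\zeta_0>0$ is an absolute constant. The function $x$ is holomorphic, $y$ is antiholomorphic, and their derivatives are $O(a)$. On this disc $\nu\geq\nu_0+|\zeta|^2/2$.

On both discs $|w|\geq a/2$, and $\Theta_*(\re x)$ varies by $o(1)$.
\end{lemma}

\pf By (\ref{Theta}), $1/\Theta_\lambda$ is Lipschitz, uniformly in $\lambda>0$. Hence on $\{|x-x_0|\leq a^{1/16}\}\subset Q'$ we have
$$
r_\lambda(x)\leq(1+o(1))\max\big(r_\lambda(x_0),a/2\big).
$$
On this set the first three derivatives of $\Theta_*$ are $O(|\log a|^4)$, and $\Theta_*''\geq1$. Points over this set with $\nu\geq\nu_0$ satisfy $|w|\geq r_\lambda(x)$, in both cases of the definition of $\Theta_*$. It therefore suffices to prove the estimates in (i) and (ii).

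By (\ref{boot}), $|\db F|\leq Ca^{7/4}$ on the same set. Interpolation with the $C^{28}$ bound, at the scale $a^{1/16}$, gives
\begin{equation}\label{dbF}
|\nabla^j\db F(x_0)|\leq Ca^{7/4-j/16}\leq a^{3/2},\qquad 0\leq j\leq3 .
\end{equation}

(i) Let $f(\zeta)=\sum_{j\leq4}\p^jF(x_0)\zeta^j/j!$ and $b=\db F(x_0)/w_0$, so that $|b|\leq a^{1/2}$. By (\ref{dbF}) and Taylor's formula,
$$
F(x_0+\zeta)=f(\zeta)+w_0\big(b\bar\zeta+O(a^{1/2}|\zeta|^2)\big)\qquad(|\zeta|\leq a^{1/2}).
$$
Take $y(\zeta)=f(\zeta)+w_0e^{-\ell(\zeta)+\bar b\zeta}$. Then $w=w_0e^{-\ell+\bar b\zeta}\big(1-b\bar\zeta+o(|\zeta|^2)\big)$. Since $\re(\bar b\zeta)=\re(b\bar\zeta)$, this gives the formula for $\log|w|$. Moreover
$$
\Theta_*(\re x)-\Theta_*(\re x_0)=\re\ell(\zeta)+\tfrac14\Theta_*''|\zeta|^2+o(|\zeta|^2).
$$
Adding the two expansions gives the bound on $\nu$.

(ii) Take $x=x_0+w_0\zeta/\p F(x_0)$ and $y=y_0+w_0(d\bar\zeta+\bar\zeta^2)$, with $d$ to be chosen. There are constants $d_1,d_2=o(1)$ such that
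\begin{gather*}
w/w_0=1-\zeta+(d-d_1)\bar\zeta+\bar\zeta^2+o(|\zeta|^2),\\
\Theta_*(\re x)-\Theta_*(\re x_0)=\re(d_2\zeta)+o(|\zeta|^2).
\end{gather*}
With $d=1+d_1-\bar d_2$ the linear terms of $\nu$ cancel, and
$$
\nu-\nu_0=\re\zeta^2-\tfrac12\re(\bar\zeta-\zeta)^2+o(|\zeta|^2)+O(|\zeta|^3).
$$
The first two terms on the right add up to $|\zeta|^2$. \fin

\begin{prop}[Maximum principle]\label{max}
Assume (\ref{boot}), and that $K$ extends to a bisolution near $\U_0\cup S_\lambda$. Then $\N\leq M$ on $S_\lambda$.
\end{prop}

\pf Otherwise $\N$ attains its maximum $\N_0>M$ over $\U_0\cup S_\lambda$ at a point $(x_0,y_0)\in S_\lambda$. We use the Cauchy-Pompeiu inequality $|f(0)|\leq\max_{|\zeta|=l}|f|+2l\max_{|\zeta|\leq l}|\db f|$.

Suppose that the maximum comes from $K_{++}$. On the first disc put
$$
f(\zeta)=w_0\exp\big(-\ell(\zeta)+|x_0|^2+2\bar x_0\zeta\big)K_{++}(x_0+\zeta,y(\zeta)).
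$$
Then $|f(0)|=\N_0$ and
$$
|f|=|wK_{++}|\,e^{|x|^2-|\zeta|^2+o(|\zeta|^2)}\leq\N_0e^{-|\zeta|^2/2}.
$$
The systems give $\db_\zeta K_{++}=p_1K_{-+}+\overline{y'}\tilde p_2K_{+-}$, so $|\db f|\leq Ca^{3/4}\N_0$. With $l=a^{1/2}$ we obtain $1\leq e^{-a/2}+Ca^{5/4}$. This is false for small $a$. The same argument applies to $\overline{K_{--}}$.

Suppose that the maximum comes from $K_{+-}$. On the second disc put $f=a^{1/4}e^{|x_0|^2}K_{+-}$. We have $|w|\geq ae^{\zeta_0^2/3}$ for $|\zeta|=\zeta_0$, so $|f|\leq\N_0e^{-\zeta_0^2/12}(1+o(1))$ there. Since $y$ is antiholomorphic, $\db_\zeta K_{+-}$ involves only $\db_xK_{+-}=p_1K_{--}$ and $\p_yK_{+-}=p_2K_{++}$, each multiplied by $O(a)$. So $|\db f|\leq Ca^{1/4}\N_0$. We obtain $1\leq e^{-\zeta_0^2/12}+o(1)$, again a contradiction. The same argument applies to $\overline{K_{-+}}$. \fin

\begin{prop}[Continuation]\label{cont}
Assume (\ref{boot}), and that $K$ extends to $\U_\lambda$. Then $K$ extends to $\U_{\lambda'}$ for some $\lambda'>\lambda$.
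\end{prop}

\pf Let $(x_0,y_0)\in S_\lambda$ with $a=r_\lambda(x_0)$. Then $\nu_0=0$, and $K$ is defined on the side $\nu>0$. We continue $K$ across this point.

\emph{Normal form.} Use the coordinates $s=-\p F(x_0)(x-x_0)/w_0$ and $t=(y-y_0)/w_0$. At the origin, the first two derivatives of $\nu-\log|1+s+t|$ are $o(1)$. The first disc of Lemma \ref{discs} is a curve $t=-\phi(s)$, with $\phi'(0)=1+o(1)$ and $\phi''(0)=o(1)$. Replace $s$ by $\phi(s)$, so that this curve is $s+t=0$. Since $\nu$ has a minimum along it, we may multiply $s$ and $t$ by a common constant $1+o(1)$ and obtain
$$
\nu=\re(s+t)+\mathsf q(s,t)+O(|s|^3+|t|^3).
$$
Here $\mathsf q$ is a real quadratic form. It is $o(1)$-close to $-\frac12\re(s+t)^2$, and it is positive definite on the line $s+t=0$. On the real hyperplane $t=-s+i\theta$, $\theta\in\R$, it reads
$$
\mathsf q=\mathsf q_0(s)+\theta\re(d_3s)+d_4\theta^2,\qquad \mathsf q_0>0,\quad d_3=o(1),\quad d_4=\tfrac12+o(1).
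$$
Pass to the coordinates $s+ds^2$ and $t-dt^2$, where now $d=d_3/2i$. On the hyperplane, this subtracts $\re d(s^2-t^2)=\theta\re(d_3s)+\theta^2\re d$ from $\mathsf q$. The new form is positive definite there. Consequently, for some $c_0>0$ and near the origin,
\begin{equation}\label{concave}
\re(s+t)>-c_0(|s|^2+|t|^2)\quad\Longrightarrow\quad\nu>0 .
\end{equation}

\emph{Crossing.} Fix a small $R>0$. For $l>0$ much smaller than $R$, let $l'=c_0l^2/20$. In both variables take
\begin{gather*}
D=\{|\re s|<l+4l',\ |\im s|<4R\},\qquad E=\{l-4l'<\re s<l,\ |\im s|<3R\},\\
\psi=\frac{\re s+l+l'}{2l}+\frac{\re s^2}{R^2}.
\end{gather*}
Take $\chi\in C_0^\infty(D)$ supported in $\{\re s<l-2l'\}$ and equal to $1$ on
$$
\{-l-2l'\leq\re s\leq l-3l',\ |\im s|\leq2R\}.
$$
For small $l$ we have $\psi\leq1$ on $\supp\chi$. Also $\psi\leq0$ where $\re s\leq-l-2l'$ or $|\im s|\geq2R$. On the closure of the cross, $\re(s+t)\geq-8l'$ and $|s|^2+|t|^2\geq l^2/2$, so $\nu>0$ there by (\ref{concave}). Since $\psi(0)>\frac12$, Lemma \ref{cross} gives a bisolution on a set $\OO$ that contains the origin.

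Start from a point near the origin with $\nu>0$, and increase $\re s$ until $s$ enters $E$. Both $\nu$ and $\psi$ increase, so the segment stays in $\OO\cap\{\nu>0\}$. By unique continuation in $s$, the new bisolution equals $K$ at the starting point.

\emph{Gluing.} Restrict each local extension to a small box in the coordinates $(x,\nu,\arg w)$, centred at its point. Every point of a box is joined to $\{\nu>0\}$ by increasing $|w|$ with $x$ fixed. Unique continuation in $y$ along these segments shows that the local extensions agree with each other, and with $K$ on $\U_\lambda$. So $K$ extends to a neighbourhood of $\U_0\cup S_\lambda$. By compactness, this neighbourhood contains $\U_0\cup S_{\lambda'}\supset\U_{\lambda'}$ for some $\lambda'>\lambda$. \fin

\subsection{Proofs of Theorems \ref{main} and \ref{local}}

\noindent\textit{Proof of Theorem \ref{local}}: Fix $\e$ as above, and with it $M$. For $u\in\mathcal Z$ and $x\in Q'$ we claim that
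\begin{equation}\label{transfer}
\binom{u^1_+}{u^1_-}(x)=\frac1{2\pi i}\oint_{|w|=a}K(x,y)\binom{u^2_+dy}{u^2_-d\bar y},
\end{equation}
whenever $K(x,\cdot)$ has been extended to $a\leq|w|\leq\frac18$. The integrand is closed, so we may take $a=\frac18$. Both sides then solve the first system on $Q'$. They agree for $|x|>1$ by (\ref{cauchy}) and (\ref{Kform}), hence on all of $Q'$.

Suppose that $K$ extends near $\U_0\cup S_\lambda$, with $\N\leq M$. We show that
\begin{equation}\label{improve}
|\db F|\leq C\delta M\,r_\lambda^{7/4}\quad\text{on }Q'.
\end{equation}
We may assume $|x|\leq1$, since $F$ is holomorphic for $|x|>1$. Return for a moment to the coordinates used before the zoom; this changes $|\db F|$ by a bounded factor. Put $\eta=F(x)$, $Z=Z_\eta$ and $Y=\db_\eta Z_\eta\in\mathcal Z$. Applying $\db_x$ to (\ref{defF}) gives
$$
p_1Z^1_-(x)+\p_\eta\Pi\cdot\db F+Y^1_+(x)\,\overline{\p F}=0,
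$$
and hence $|\db F|\leq C(|Z^1_-(x)|+|Y^1_+(x)|)$.

Since $Z^1_+(x)=0$, we may subtract a bounded multiple of $Z$ from $Y$ and assume $\p Y^2_+(\eta)=0$. Differentiating $Z^2_{\eta,\pm}(\eta)=0$ in $\bar\eta$ gives $Y^2_\pm(\eta)=0$. By (\ref{Du}), $\p Z^2_-$ and $\db Y^2_+$ also vanish at $\eta$. Thus $Z^2_+$ and $Y^2_-$ vanish at $\eta$, while $Z^2_-$ and $Y^2_+$ vanish there together with their first derivatives.

In the zoomed coordinates, take $a=\min(r_\lambda(x),\e)$. On the circle $|w|=a$ we have
$$
|Z^2_+|+|Y^2_-|\leq C\delta a,\qquad |Z^2_-|+|Y^2_+|\leq C\delta^2a^2 .
$$
So (\ref{transfer}) gives
$$
|Z^1_-(x)|+|Y^1_+(x)|\leq CMa\big(a^{-1/4}\delta a+a^{-1}\delta^2a^2\big)\leq C\delta Ma^{7/4}.
$$
This proves (\ref{improve}). We now fix $\delta$ so that $C\delta M\leq\frac12$.

Consider the set of $\lambda\geq0$ for which $K$ extends to $\U_\lambda$ and (\ref{boot}) holds. It is a closed interval containing $0$. Let $\lambda$ belong to it. By Proposition \ref{cont}, $K$ extends to some $\U_{\lambda'}$ with $\lambda'>\lambda$, which is a neighbourhood of $\U_0\cup S_\lambda$. Proposition \ref{max} then gives $\N\leq M$ on $S_\lambda$. By (\ref{improve}), inequality (\ref{boot}) holds with a factor $\frac12$, and so it persists for slightly larger $\lambda$. The interval is therefore $[0,\infty)$.

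For $\re x\geq\frac12$ we have $r_\lambda(x)\to0$ as $\lambda\to\infty$. Hence $F$ is holomorphic near $x=1$. Let $x$ be near $1$, and let $u\in\mathcal Z$ satisfy $u^2(F(x))=0$. Then (\ref{transfer}) gives $u^1_+(x)=O(a^{3/4})$ for arbitrarily small $a$, so $u^1(x)=0$. Extend $c$ as the quotient $u^1/(u^2\circ F)$ for one pair in $\mathcal Z$ that does not vanish at the base point. By linearity, $u^1=c\cdot u^2\circ F$ near that point for all $u\in\mathcal Z$. In the original coordinates, the operator
$$
f\mapsto L_1(c\cdot f\circ F)-|F'|^2c\cdot(L_2f)\circ F
$$
has order at most one. It annihilates the functions $u^2$, $u\in\mathcal Z$, whose first jets are arbitrary. So it is zero. \fin

\noindent\textit{Proof of Theorem \ref{MainLabel}}\label{MainLabel0}: We may assume that $\K$ is finite.

\emph{Step 1: the set $U$.} For $f\in C_0^\infty(U)$, Assumption 2 gives $\mathsf G^1_kP^2_kf=\mathsf G^2_kP^2_kf=f$ on $U$. Applying $P^1_k$, we get $P^1_k=P^2_k$ on $U$. Now
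$$
P_k=-\rho^{-1}\mathrm{tr}_h(\nabla-i\theta_k)\rho(\nabla-i\theta_k)+\Gamma^{ab}(k_a-q\A_a)(k_b-q\A_b)+\mu^2 .
$$
So $h$, $d\log\rho$, $\theta_k$ and $\Gamma^{ab}(k_a-q\A_a)(k_b-q\A_b)$ agree on $U$ for $k\in\K$. Since $\K$ is determining, $g$ and $q\A$ agree over $U$. Hence $L^1_k=L^2_k$ on $U$. The kernels $G^j_k$ of $\rho_j^{1/2}\mathsf G^j_k\rho_j^{-1/2}$, taken with respect to the area form of $h_j$, agree on $U\times U$.

Orient $X_1$ and $X_2$ compatibly on $U$, so that they become Riemann surfaces. In holomorphic coordinates, $-\frac14L^j_k$ times the area density is of the form (\ref{L}), with Green function $-4G^j_k$. Intertwining does not depend on the coordinates.

\emph{Step 2: the maximal matching.} A \emph{matching} consists of a connected open set $W$ with $U\subset W\subset X_1$, a map $F:W\to X_2$ and functions $c_k$, $k\in\K$. We require that $(F,c_k)$ intertwine $L^1_k$ and $L^2_k$, and that $F=\mathrm{id}$ and $c_k=1$ on $U$. For $y\in U$, unique continuation in $x$ outside the discrete set of poles gives
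\begin{equation}\label{rows}
G^1_k(x,y)=c_k(x)\,G^2_k(F(x),y),\qquad x\in W .
\end{equation}
By Lemma \ref{jets}(i), this relation determines $F(x)$ and $c_k(x)$ from $x$, and it forces $F$ to be injective. So any two matchings agree where both are defined, and there is a maximal one. From now on $W$ is its domain. Unique continuation in $y$ turns (\ref{rows}) into (\ref{GG}) on $W\times W$.

\emph{Step 3: the geometry on $W$.} Write $F^*h_2=\psi^2h_1$ with $\psi>0$, and pull back all objects on $X_2$ by $F$. Comparing coefficients in (\ref{Lk}) gives
\begin{equation}\label{coef}
\theta^2_k=\theta^1_k+i\,dc_k/c_k,\qquad V^1_k=\psi^2V^2_k\qquad(k\in\K).
\end{equation}
Since $\K$ is determining, the second identity holds between polynomials in $k$. Its quadratic part gives $\Gamma_2=\psi^2\Gamma_1$, and hence $\rho_2=\psi^2\rho_1$. Its linear part shows that the functions $q\A_a$ agree. Its constant part then reads
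$$
\mu^2+\frac{\Delta_{h_1}\rho_1^{1/2}}{\rho_1^{1/2}}=\mu^2\psi^2+\frac{\Delta_{h_1}(\psi\rho_1^{1/2})}{\psi\rho_1^{1/2}},
$$
that is,
$$
\rho_1^{-1}\mathrm{div}_{h_1}(\rho_1\nabla\psi)+\mu^2\psi(\psi+1)(\psi-1)=0 .
$$
This is a linear elliptic equation for $\psi-1$, which vanishes on $U$. So $\psi=1$ on $W$. Thus $F$ preserves $h$, $\Gamma$, $\rho$ and $q\A_a$.

\emph{Step 4: $W=X_1$.} Otherwise there is a coordinate disc in $W$ whose boundary circle passes through a point $x_0\in\p W$. After a M\"obius transformation, $x_0=0$ and $W$ contains a half-disc $H$. The map $F$ is Lipschitz on $H$ and preserves $\rho$. By (C), it has a limit in $X_2$ as $x\to0$ in $H$. Theorem \ref{local} extends each $(F,c_k)$ to a small disc $O$ around $x_0$. The extension of $F$ is holomorphic, so it does not depend on $k$. By unique continuation, (\ref{rows}) holds on $O$. Hence the extension agrees with the given matching on all of $O\cap W$. This contradicts maximality.

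The map $F$ is also onto. If not, take a path of finite length in $F(X_1)$ that ends at a boundary point of $F(X_1)$. Its preimage converges in $X_1$ by (C), which is absurd.

\emph{Step 5: the isometry.} By (\ref{coef}), $\theta^1_k-F^*\theta^2_k$ is closed for $k\in\K$. The set $\K$ lies in no line if $q\ne0$, and in no line through the origin if $q=0$. So the forms $\vartheta^a_1-F^*\vartheta^a_2$ and $q(\A_{X,1}-F^*\A_{X,2})$ are closed. They vanish on $U$, and they are exact because $X_1$ is simply connected. Write $\vartheta^a_1-F^*\vartheta^a_2=d\chi^a$ with $\chi^a=0$ on $U$. By (\ref{metric}), the map $\Psi$ has the required properties. \fin

\section{The inverse problem for the reflection matrices}\label{s4}

\subsection{Uniqueness from finitely many modes}

\begin{theorem}\label{refl}
Consider two regular black holes with the same far region, probed by fields with the same $\mu$ and $q$. Let $\K$ be a determining set of modes that are non-resonant for both. If $R_1(k)=R_2(k)$ for all $k\in\K$, then the two spacetimes are isometric, by an isometry equal to the identity on the far region. If $q\neq0$, this isometry also identifies the electromagnetic fields.
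\end{theorem}

By Lemma \ref{lap}(i), such sets $\K$ exist for any two regular black holes. The theorem applies in particular if $R$ is known on an arbitrarily small interval of non-resonant energies for $m=0,1$, and also for $m=2$ when $q\ne0$. This is the analogue for general rotating metrics of the last theorem of \cite{DN2}.\medskip

\pf Fix $k\in\K$. By (\ref{R}), the solutions $u_l^1$ and $u^2_l$ agree in the far region. Consider a source $f=f_0(\xi)Y_l$ with compact support in the far region. Let $v=v_0(\xi)Y_l$ be the solution of $\PP v=f$ that vanishes for $\xi$ below the support of $f_0$, extended by zero to the rest of $\Sigma$. For large $\xi$ we have $v_0=\alpha f_l^-+\beta f_l^+$. Thus $v-\alpha u^j_l$ is the outgoing solution with source $f$ on the $j$-th black hole, and in the far region it does not depend on $j$. By linearity and continuity, the two Green operators have the same response on the far region. Theorem \ref{main} now gives the isometry away from the axis.

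This isometry preserves $\p_t$ and $\Phi$. So it preserves $N$ and the Riemannian metric $g+2N^2(dt+\vartheta)^2$. The axis has codimension two, so the map extends across it to a bijection that preserves Riemannian distances. This extension is smooth by the Myers-Steenrod theorem. \fin

\subsection{Optimality of the set of modes}

\begin{prop}\label{sharp}
Let $q=\mu=0$, and suppose that $\K$ is not determining. Take any exterior and disjoint nonempty open sets $U,O\subset X$. There are arbitrarily small smooth perturbations of $g$, compactly supported over $O$, with the following properties. They have the same responses on $U$ for all $k\in\K$, for corresponding Green operators. They are not related to $g$ by an isometry as in Theorem \ref{main}. If $g$ is a regular black hole and $O$ is disjoint from the far region, they also have the same reflection matrices at the non-resonant modes of $\K$.
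\end{prop}

\pf Let $s_0+S^{ab}k_ak_b$ be a nonzero polynomial that vanishes on $\K$. Keep the $\vartheta^a$ unchanged, and put
$$
\tilde h=\psi^2h,\qquad \tilde\Gamma^{ab}=\psi^{-2}(\Gamma^{ab}+fS^{ab}),
$$
where $f$ and $\psi-1$ are small and compactly supported in $O$. Then
\begin{equation}\label{rhot}
\tilde\rho=\psi^2|\det(\Gamma^{-1}+fS)|^{-1/2}.
\end{equation}
By (\ref{Lk}), we have $\psi^2\tilde L_k=L_k$ for all $k\in\K$ as soon as
$$
\tilde\rho^{-1/2}\Delta_h\tilde\rho^{1/2}-\rho^{-1/2}\Delta_h\rho^{1/2}=s_0f .
$$
If $s_0\neq0$, choose a small nontrivial perturbation $\tilde\rho$ of $\rho$, compactly supported in $O$, and let this equation define $f$. If $s_0=0$, choose $\tilde\rho=\rho$ and any small $f\not\equiv0$. In both cases let (\ref{rhot}) define $\psi$.

Then $\tilde P_k$ is obtained from $P_k$ by multiplying on the left and on the right by positive functions equal to $1$ outside $O$. So the Green operators correspond, and the responses on $U$ and the reflection matrices are unchanged. For an isometry as in Theorem \ref{main}, $F$ would be a holomorphic map of $X$ equal to the identity on $U$, hence everywhere. This would force $\psi=1$ and $\tilde\Gamma=\Gamma$, contrary to our choices. \fin

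A set of three modes is never determining, since the polynomials $s_0+S^{ab}k_ak_b$ form a space of dimension four. A set of modes with a single energy $\omega_0$ is not determining either, since $\omega^2-\omega_0^2$ vanishes on it. For the wave equation, four modes and two energies are therefore exactly what is needed.

% The heading of the second proof in Section 3.4 refers to Theorem 3.1.
\makeatletter
\immediate\write\@auxout{\string\newlabel{MainLabel}{{3.1}{}}}
\makeatother

\end{document}
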